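\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{{|\kern-0.25ex|\kern-0.25ex| #1 |\kern-0.25ex|\kern-0.25ex|}}

\title[Coarse rigidity of $L_p$]{The uniform and coarse structures of $L_p$ are unique for $2<p<\infty$}
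\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for $2<p<\infty$, a Banach space which is uniformly homeomorphic, or just coarsely equivalent, to $L_p[0,1]$ must be linearly isomorphic to $L_p[0,1]$. For these exponents, this solves a problem which appears in the surveys of Lindenstrauss and of Godefroy, Lancien and Zizler. The main step is a one-sided result: if the bounded subsets of $L_p$ coarsely factor through a subspace $X$ of $L_p$, then $X$ contains a linear copy of $L_p$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about recovering the linear structure of $L_p=L_p[0,1]$ from its large scale geometry. All Banach spaces are real and all subspaces are closed. Recall, a map $\psi$ between subsets of Banach spaces is \emph{coarse} if
\[\omega_\psi(t)=\sup\{\|\psi(x)-\psi(y)\|\mid \|x-y\|\leq t\}<\infty\ \text{ for all }t>0,\]
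and a sequence $(\psi^n)_n$ is \emph{equi-coarse} if $\sup_n\omega_{\psi^n}(t)<\infty$ for all $t>0$. Banach spaces $X$ and $Y$ are \emph{coarsely equivalent} if there are coarse maps $\psi\colon Y\to X$ and $\phi\colon X\to Y$ whose two compositions are at bounded distance from the identities. Uniformly homeomorphic Banach spaces are coarsely equivalent.

Uniformly homeomorphic separable spaces need not be isomorphic (\cite{Ribe84}). On the other hand, P. Enflo proved that $\ell_2$ is determined by its uniform structure (\cite{Enflo}), and W. Johnson, J. Lindenstrauss and G. Schechtman, building on \cite{Bourgain,Gorelik}, proved the same for $\ell_p$ with $1<p<\infty$ (\cite{JLS}). For $L_p$, the work of M. Ribe and of S. Heinrich and P. Mankiewicz gives the following:

\begin{theorem}\emph{(}\cite{Ribe78,HM}\emph{)}\label{ThmKnown}
Let $1<p<\infty$. A Banach space which is uniformly homeomorphic to $L_p$ is isomorphic to a complemented subspace of $L_p$.
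\end{theorem}

Whether such a space must be isomorphic to $L_p$ itself is asked in \cite[Problem (4)]{Lin} and in \cite[Problem 1]{GLZ}. The answer is positive for \emph{Lipschitz} equivalences, which can be differentiated in both directions (\cite{HM}). For uniform homeomorphisms, as far as we know, the problem has been open for every $p\neq 2$. There are two difficulties:
\begin{enumerate}[(I)]
\item There are uncountably many nonisomorphic complemented subspaces of $L_p$ with the local structure of $L_p$ (\cite{BRS}). Some small ones have been excluded: $\ell_p$ in \cite{Bourgain,Gorelik}, and $\ell_p\oplus\ell_2$ and its subspaces in \cite{KR}.
\item\label{ItemII} To exclude all of them, one must build a whole Haar system. However, a coarse map gives no information on functions with very small support, and passing to an ultrapower forgets which complemented subspace one started with.
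\end{enumerate}
Our main result solves the problem for all $p>2$.

\begin{theorem}\label{ThmMain}
Let $2<p<\infty$. If a Banach space is coarsely equivalent to $L_p$, and in particular if it is uniformly homeomorphic to $L_p$, then it is linearly isomorphic to $L_p$.
\end{theorem}

We do not settle the case $1<p<2$ (see Remark \ref{RemarkSmallp}).

Much less than an equivalence is needed in the proof. The next definition uses equi-coarse maps on larger and larger balls, as in \cite[Definition 1.2]{Braga}, and it allows sublinear errors, as in \cite{BragaLancien}. The closed unit ball of $Y$ is denoted by $B_Y$.

\begin{definition}\label{DefiFactor}
Let $X$ and $Y$ be Banach spaces. The \emph{bounded subsets of $Y$ coarsely factor through $X$} if there are equi-coarse sequences $(\psi^n\colon n\cdot B_Y\to X)_n$ and $(\phi^n\colon X\to Y)_n$ such that
\[\lim_n\frac1n\sup_{y\in n\cdot B_Y}\|\phi^n(\psi^n(y))-y\|=0.\]
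\end{definition}

\begin{theorem}\label{ThmFactor}
Let $2<p<\infty$ and let $X$ be a subspace of $L_p$. If the bounded subsets of $L_p$ coarsely factor through $X$, then $L_p$ linearly isomorphically embeds into $X$.
\end{theorem}

This leads to a nonlinear form of Pe\l czy\'nski's decomposition theorem, which contains Theorem \ref{ThmMain}:

\begin{corollary}\label{CorDecomp}
Let $2<p<\infty$ and let $X$ be a Banach space. If the bounded subsets of each of $X$ and $L_p$ coarsely factor through the other space, then $X$ is linearly isomorphic to $L_p$.
\end{corollary}

Let us describe the method. In \cite[Theorem 1.3]{Braga}, B. Braga separates the operator spaces $(R,C)_\theta$ by placing $n$ weakly null vectors in a matrix and applying a coarse map to each entry. As the map has an affine upper bound, two different powers of $n$ are forced to be comparable. Our argument contains a similar comparison, for random vectors rather than matrices. A sum of $N$ independent random sign functions has norm of order $N^{1/2}$, while the part of its image which behaves like a disjoint sum has norm at most of order $N^{1/p}$. After smoothing, the image is therefore governed by its pointwise variance. Recording how much of this variance comes from the signs located in each set produces a random measure, and a second comparison of powers shows that this measure has atoms whose positions are truly random. An atom is visible in arbitrarily small sets, and this is what overcomes \eqref{ItemII}.

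Several other ingredients have precedents. Comparisons of growth rates along iterated weak limits go back to N. Kalton and N. Randrianarivony (\cite{KR}), and the smoothing of coarse maps by averaging goes back to J. Bourgain (\cite{Bourgain}). Limits of square functions are used to find copies of $L_p$ in \cite[Section 9]{JMST}, and limiting conditional variances are used to find copies of $\ell_p(\ell_2)$ in \cite{HOS}. Atoms of random measures detect copies of $L_p$, for $p\leq 1$, in \cite{Kalton78}. Lemma \ref{LemmaHyper} is a simple relative of the global hypercontractive inequalities of \cite{KLLM}.

Section \ref{SectionLinear} contains the linear part of the argument and Section \ref{SectionNoise} the probabilistic part. The results above are proved in Section \ref{SectionMain}.

\section{Preliminaries}

\subsection{Basics on $L_p$}
Throughout, $2<p<\infty$, $q$ is the conjugate exponent of $p$, and $r=p/2$; so $L_r$ is reflexive. We fix a nonprincipal ultrafilter $\cU$ on $\N$.

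All Lebesgue spaces are realized on $\Delta=\{-1,1\}^\N$ with its uniform probability, denoted by $|\cdot|$. We let $\cD_n$ be the partition of $\Delta$ determined by the first $n$ coordinates, $E_n$ be the corresponding conditional expectation, and $\cA$ be the countable algebra of clopen subsets of $\Delta$. The symbol $\E$ is reserved for expectations over auxiliary probability spaces.

By Khintchine's inequality, there is $\kappa=\kappa(p)\geq 1$ such that
\begin{equation}\label{EqKhintchine}
\E\Big|\sum_j\xi_j\Big|^p\leq\kappa^p\,\E\Big(\sum_j\xi_j^2\Big)^{p/2}
\end{equation}
for all independent symmetric random variables $(\xi_j)_j$. By Paley's theorem, the Haar system $(h_i)_i$ satisfies $\|\sum_i a_ih_i\|_p\approx\|\sum_i a_i^2h_i^2\|_r^{1/2}$. We also need the Burkholder--Rosenthal inequality (\cite{Burkholder}): if $s_1<s_2<\ldots$ and $d_k\in (E_{s_{k+1}}-E_{s_k})(L_p)$, then
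\begin{equation}\label{EqBurkholder}
\Big\|\sum_kd_k\Big\|_p\approx\Big\|\sum_kE_{s_k}(d_k^2)\Big\|_r^{1/2}+\Big(\sum_k\|d_k\|_p^p\Big)^{1/p}.
\end{equation}
The implicit constants depend only on $p$.

\subsection{Random measures}
A \emph{random measure} is a family $\nu=(\nu_\omega)_{\omega\in\Delta}$ of finite positive Borel measures on $\Delta$ such that, for each Borel set $A$, the function $\nu(A)\colon\omega\mapsto\nu_\omega(A)$ belongs to $L_r$.

By compactness, a finitely additive map $\cA\to[0,\infty)$ extends uniquely to a Borel measure. As $\cA$ is countable, every finitely additive map from $\cA$ into the positive cone of $L_r$ therefore comes from an essentially unique random measure. For the same reason, if $\nu(A)\leq\lambda(A)$ for all $A\in\cA$, then $\nu_\omega\leq\lambda_\omega$ for almost all $\omega$; we then write $\nu\leq\lambda$.

We give random measures the topology of weak convergence in $L_r$ of $\nu(A)$, for each $A\in\cA$. For every $M>0$, those with $\|\nu(\Delta)\|_r\leq M$ form a compact metrizable set.

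\subsection{Coarse factorizations}
We will use Definition \ref{DefiFactor} in a rescaled form.

\begin{remark}\label{RemarkRescale}
Suppose the bounded subsets of $Y$ coarsely factor through $X$. Cutting segments into pieces of length at most $1$, we find $L\geq 1$ such that $\omega_{\psi^n}(t)$ and $\omega_{\phi^n}(t)$ are at most $Lt+L$ for all $n$ and $t$. Given $R,\delta>0$, take $n$ large and let $\psi(y)=\frac Rn\psi^n(\frac nRy)$ and $\phi(x)=\frac Rn\phi^n(\frac nRx)$. Then $\psi\colon R\cdot B_Y\to X$ and $\phi\colon X\to Y$ satisfy
\begin{equation}\label{EqMaps}
\omega_\psi(t)\leq Lt+\delta,\quad\omega_\phi(t)\leq Lt+\delta,\quad\text{and}\quad\|\phi(\psi(y))-y\|\leq\delta
\end{equation}
for all $t\geq0$ and all $y\in R\cdot B_Y$. Notice that $L$ depends on neither $R$ nor $\delta$. Replacing the maps by $\psi-\psi(0)$ and $\phi(\,\cdot+\psi(0))$, we can also assume that $\psi(0)=0$.
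\end{remark}

The next proposition is the version of Theorem \ref{ThmKnown} which we need. The argument is the one of \cite{HM}.

\begin{proposition}\label{PropComplemented}
If the bounded subsets of a Banach space $X$ coarsely factor through $L_p$, then $X$ is isomorphic to a complemented subspace of $L_p$.
\end{proposition}

\begin{proof}
Let $\psi_n\colon n\cdot B_X\to L_p$ and $\phi_n\colon L_p\to X$ be given by Remark \ref{RemarkRescale} for $R=n$ and $\delta=1/n$. The images under the maps $\phi_n$ of a countable dense subset of $L_p$ have dense union, so $X$ is separable. These sequences induce Lipschitz maps $\Psi\colon X\to(L_p)^\cU$ and $\Phi\colon(L_p)^\cU\to X^\cU$ whose composition is the diagonal embedding. The range of $\Psi$ lies in a separable closed sublattice $W$ of $(L_p)^\cU$. Being a separable $L_p(\mu)$-space, $W$ is isometric to a complemented subspace of $L_p$.

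A Lipschitz map from a separable space into a reflexive one is G\^ateaux differentiable somewhere (\cite[Chapter 6]{BL}). Let $U\colon X\to W$ be the derivative of $\Psi$ at such a point $x_0$. Since $\Psi$ is bi-Lipschitz, $U$ is an isomorphic embedding, so $X$ is reflexive. Composing $\Phi$ with the weak limit map $X^\cU\to X$, we obtain a Lipschitz left inverse $\Phi'\colon W\to X$ of $\Psi$. Then
\[w\in W\mapsto\text{weak-}\lim_{n\to\cU}n\big(\Phi'(\Psi(x_0)+w/n)-x_0\big)\in X\]
is a Lipschitz left inverse of $U$. So, $U(X)$ is a reflexive subspace of $W$ which is a Lipschitz retract. By a theorem of Lindenstrauss, such subspaces are linearly complemented (\cite[Chapter 7]{BL}).
\end{proof}

\section{Random measures and copies of $L_p$}\label{SectionLinear}

In this section, $X$ is a subspace of $L_p$. We show that, unless $X$ contains $L_p$, a random measure built from squares of elements of $X$ can be split almost evenly.

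Let $\cV_0(X)$ be the set of all $v\in L_r$ for which there is a weakly null sequence $(y_k)_k$ in $X$ with $y_k^2\to v$ weakly in $L_r$. We call $(y_k)_k$ a \emph{witness} for $v$. The set $\cV_0(X)$ is stable under multiplication by nonnegative scalars, so its closed convex hull $\cV(X)$ is a closed convex cone. We start with a gliding hump argument (cf. \cite{JMST,HOS}).

\begin{lemma}\label{LemmaCone}
Let $(v_i)_i$ be a sequence of nonzero elements of $\cV(X)$. Then there is $(z_i)_i$ in $X$ such that $\|\sum_ia_iz_i\|_p\approx\|\sum_ia_i^2v_i\|_r^{1/2}$ for all finitely supported $(a_i)_i$.
\end{lemma}

\begin{proof}
We can assume that $\|v_i\|_r=1$ for all $i$. As each $v_i$ is nonnegative, $\sigma(a)=\|\sum_ia_i^2v_i\|_r^{1/2}$ is at least $\max_i|a_i|$. Fix $\eta\in(0,1/4)$ and let $\eta_i=2^{-i}\eta$.

Each $v_i$ can be approximated by finite sums of elements of $\cV_0(X)$. If $w\in\cV_0(X)$ has a witness bounded by $b$, then $w$ is the sum of $n$ copies of $w/n$, each with a witness bounded by $bn^{-1/2}$, and $n(bn^{-1/2})^p\to0$. Hence, there are a partition of $\N$ into successive finite intervals $(K_i)_i$ and elements $w_k\in\cV_0(X)$, with witnesses bounded by $b_k$, such that
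\[\Big\|v_i-\sum_{k\in K_i}w_k\Big\|_r\leq\eta_i\ \text{ and }\ \sum_{k\in K_i}(2b_k)^p\leq\eta_i\ \text{ for all }i.\]

We now pick integers $s_1<s_2<\ldots$ and terms $y_k$ of the witnesses for $w_k$ such that $d_k=(E_{s_{k+1}}-E_{s_k})y_k$ satisfies
\[\|y_k-d_k\|_p\leq\frac{\eta_i}{\#K_i}\ \text{ and }\ \|E_{s_k}(d_k^2)-w_k\|_r\leq\frac{\eta_i}{\#K_i}\ \text{ for }k\in K_i.\]
Indeed, suppose $s_k$ was chosen with $E_{s_k}w_k$ close enough to $w_k$. As $E_{s_k}$ has finite rank, a far enough term $y_k$ has $E_{s_k}y_k$ close to $0$ and $E_{s_k}(y_k^2)$ close to $E_{s_k}w_k$. Then take $s_{k+1}$ so large that $E_{s_{k+1}}$ almost fixes both $y_k$ and $w_{k+1}$.

Let $z_i=\sum_{k\in K_i}y_k$ and $z_i'=\sum_{k\in K_i}d_k$, and apply \eqref{EqBurkholder} to $\sum_ia_iz_i'$. The square of the first term on the right-hand side differs from $\sigma(a)^2$ by at most $2\eta\sigma(a)^2$, and the second term is at most $\sigma(a)$. So, $\|\sum_ia_iz_i'\|_p\approx\sigma(a)$ with constants independent of $\eta$. Since $\|\sum_ia_i(z_i-z_i')\|_p\leq\eta\sigma(a)$, it suffices to take $\eta$ small.
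\end{proof}

\begin{definition}
Given $M>0$, we let $\cQ(X,M)$ be the closure of the set of random measures $\nu$ with $\|\nu(\Delta)\|_r\leq M$ which are finite sums of the form
\[\nu(A)=\sum_i m_i(A)\,y_i^2,\]
where each $y_i$ is in $X$ and each $m_i$ is a finite positive Borel measure on $\Delta$.
\end{definition}

\begin{proposition}\label{PropAtoms}
Suppose $L_p$ does not isomorphically embed into $X$, and let $\nu\in\cQ(X,M)$. Then there is a countable $\Gamma\subset\Delta$ such that, for almost all $\omega$, every atom of $\nu_\omega$ belongs to $\Gamma$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the set of atoms of the finite measure $A\mapsto\int\nu_\omega(A)\,d\omega$, and suppose the conclusion fails. The function $(\omega,s)\mapsto\nu_\omega(\{s\})$ is jointly measurable, since it is the limit of $\sum_{I\in\cD_n}\nu_\omega(I)1_I(s)$. Hence, for some $a>0$, the restrictions $\alpha_\omega$ of $\nu_\omega$ to the finite sets
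\[\Gamma_\omega=\{s\in\Delta\setminus\Gamma\mid\nu_\omega(\{s\})\geq a\}\]
form a nonzero random measure $\alpha$. The finite measure $\mu_0(A)=\int\alpha_\omega(A)\,d\omega$ is nonzero and, by the choice of $\Gamma$, it has no atoms.

\begin{claim}
There is a random measure $\lambda$ such that $\alpha\leq2\lambda$ and $\lambda(A)\in\cV(X)$ for all $A\in\cA$.
\end{claim}

\begin{proof}
The functions $(y,y^*)\mapsto y^*(E_ny)$ are continuous on the weakly compact set $B_X\times B_{X^\perp}$, they are bounded by $1$, and they tend to $0$ pointwise. So, they form a weakly null sequence of continuous functions. By Mazur's theorem, for each $t\in\N$ there is a convex combination $R_t$ of $(E_n)_{n\geq t}$ such that $\mathrm{dist}(R_ty,X)\leq1/t$ for all $y\in B_X$.

Write $\nu=\lim_k\nu^k$, where $\nu^k(A)=\sum_im_{ki}(A)y_{ki}^2$ and $\|\nu^k(\Delta)\|_r\leq M$. Let
\[\lambda^{t,k}(A)=\sum_im_{ki}(A)(y_{ki}-R_ty_{ki})^2\ \text{ and }\ \beta^{t,k}(A)=\sum_im_{ki}(A)\|R_ty_{ki}\|_\infty^2.\]
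Then $\nu^k\leq2\lambda^{t,k}+2\beta^{t,k}$. The measure $\beta^{t,k}$ does not depend on $\omega$, and its mass is at most $\|R_t\|^2_{L_2\to L_\infty}M$. Given $k$ and $A$, consider the random vector $Y=\sum_i\eps_im_{ki}(A)^{1/2}y_{ki}\in X$, where $(\eps_i)_i$ are independent uniform signs. By orthogonality and \eqref{EqKhintchine},
\begin{equation}\label{EqY}
\lambda^{t,k}(A)=\E(Y-R_tY)^2\ \text{ and }\ \E\|Y\|_p^2\leq\kappa^2M.
\end{equation}
In particular, $\|\lambda^{t,k}(\Delta)\|_r\leq4\kappa^2M$. So, we can define
\[\lambda^t=\lim_{k\to\cU}\lambda^{t,k},\quad\beta^t=\lim_{k\to\cU}\beta^{t,k},\quad\text{and}\quad\lambda=\lim_{t\to\cU}\lambda^t.\]

We have $\nu\leq2\lambda^t+2\beta^t$. The set of atoms of $\beta^t$ is countable, hence $\mu_0$-null, so it misses $\Gamma_\omega$ for almost all $\omega$. For such $\omega$, $\beta^t(\Gamma_\omega)=0$. Restricting the last inequality to $\Gamma_\omega$ gives $\alpha\leq2\lambda^t$ for all $t$, and so $\alpha\leq2\lambda$.

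Now let $g\in L_r^*$ be a functional which is nonpositive on $\cV_0(X)$, and let
\[\gamma_t=\sup_{y\in B_X}\langle g,(y-R_ty)^2\rangle\geq0.\]
For any sequence $(y_t)_t$ in $B_X$, the vectors $u_t=y_t-R_ty_t$ are weakly null, because $R_t^*$ tends strongly to the identity of $L_q$. Moreover, $\mathrm{dist}(u_t,X)\to0$. Thus, every weak limit of a subsequence of $(u_t^2)_t$ is in $\cV_0(X)$, and it follows that $\gamma_t\to0$. By \eqref{EqY}, $\langle g,\lambda^{t,k}(A)\rangle\leq\gamma_t\kappa^2M$, so $\langle g,\lambda(A)\rangle\leq0$ for all $A\in\cA$. By the Hahn--Banach theorem, $\lambda(A)\in\cV(X)$.
\end{proof}

Define a finite measure by $\mu_1(A)=\int\lambda_\omega(A)\lambda_\omega(\Delta)^{r-1}\,d\omega$. Every bounded Borel function $h\geq0$ satisfies
\begin{equation}\label{EqSandwich}
2^{-r}a^{r-1}\int h^r\,d\mu_0\leq\int\Big(\int h\,d\lambda_\omega\Big)^rd\omega\leq\int h^r\,d\mu_1.
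\end{equation}
The second inequality is H\"older's. The first holds since $\alpha\leq2\lambda$ and
\[\Big(\int h\,d\alpha_\omega\Big)^r\geq\sum_{s\in\Gamma_\omega}h(s)^r\alpha_\omega(\{s\})^r\geq a^{r-1}\int h^r\,d\alpha_\omega.\]
By \eqref{EqSandwich}, $\|\lambda(A)-\lambda(B)\|_r^r\leq\mu_1(A\triangle B)$. Approximating Borel sets by clopen ones, we obtain that $\lambda(B)\in\cV(X)$ for every Borel set $B$.

It also follows from \eqref{EqSandwich} that $\mu_0\ll\mu_1$. Pick $c>0$ such that $B=\{d\mu_0/d\mu_1\geq c\}$ has positive $\mu_0$-measure. As $\mu_0$ has no atoms, successive halving gives a Haar system $(h_i)_i$ on $(B,\mu_0)$, say $h_i^2=1_{B_i}$. For $h$ supported in $B$, the three terms in \eqref{EqSandwich} are comparable. Hence, with constants independent of $(a_i)_i$,
\[\Big\|\sum_ia_i^2\lambda(B_i)\Big\|_r^{1/2}\approx\Big\|\sum_ia_i^2h_i^2\Big\|_{L_r(\mu_0)}^{1/2}\approx\Big\|\sum_ia_ih_i\Big\|_{L_p(\mu_0)}.\]
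By Lemma \ref{LemmaCone}, $X$ contains a sequence equivalent to the Haar basis of $L_p$, which contradicts the hypothesis.
\end{proof}

\begin{corollary}\label{CorSplit}
Suppose $L_p$ does not isomorphically embed into $X$. Then, for all $\nu\in\cQ(X,M)$ and all $m\in\N$, there are disjoint $A_1,\ldots,A_m\in\cA$ such that
\[\sum_{l=1}^m|A_l|\geq\frac34\ \text{ and }\ \max_{l\leq m}\|\nu(A_l)\|_r\leq\frac{2M}m.\]
\end{corollary}

\begin{proof}
Let $\Gamma$ be given by Proposition \ref{PropAtoms} and let $\nu'(A)=\nu(A\setminus\Gamma)$. By dominated convergence, there is a finite $\Gamma_0\subset\Gamma$ with $\|\nu(\Gamma\setminus\Gamma_0)\|_r\leq M/(2m)$. Pick $A_0\in\cA$ containing $\Gamma_0$ with $|A_0|\leq1/4$.

Color the members of $\cD_n$ independently and uniformly with $m$ colors, and let $C_l$ be the union of those with color $l$. For fixed $\omega$, the random variable $\nu_\omega'(C_l)$ is bounded by $\nu_\omega(\Delta)$, has mean $\nu'_\omega(\Delta)/m$, and has variance at most $\sum_{I\in\cD_n}\nu_\omega'(I)^2$. For almost all $\omega$, $\nu'_\omega$ has no atoms, so this variance tends to $0$ as $n\to\infty$. By dominated convergence,
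\[\lim_n\E\sum_{l=1}^m\|\nu'(C_l)-\nu'(\Delta)/m\|_r^r=0.\]
Fix $n$ and a coloring with $\|\nu'(C_l)\|_r\leq3M/(2m)$ for all $l$, and let $A_l=C_l\setminus A_0$. As $\nu(A_l)\leq\nu'(C_l)+\nu(\Gamma\setminus\Gamma_0)$, these sets are as required.
\end{proof}

\section{Noise operators on product spaces}\label{SectionNoise}

Let $Z=Z_1\times\ldots\times Z_N$ be a product of finite probability spaces, and let $P_j$ be the operator which integrates out the $j$-th variable. For $\rho\in(0,1]$, let
\[T_\rho=\prod_{j=1}^N\big(P_j+\rho(\mathrm{Id}-P_j)\big).\]
So, $T_\rho g(x)$ is the expected value of $g$ after each coordinate of $x$ is resampled, independently, with probability $1-\rho$. These operators are contractions on $L_p(Z)$, and $T_\rho T_{\rho'}=T_{\rho\rho'}$. We need a hypercontractive inequality whose constants depend neither on $N$ nor on the spaces $Z_j$.

\begin{lemma}\label{LemmaHyper}
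There is $\rho_0=\rho_0(p)\in(0,1)$ such that every $g\colon Z\to\R$ satisfies
\[\|T_{\rho_0}g\|_p^p\leq\|g\|_2^p+\sum_{j=1}^N\|g-P_jg\|_p^p.\]
\end{lemma}

\begin{proof}
On a Hilbert space $H$, the second derivative of $\|\cdot\|^p$ at $u$ has norm at most $p(p-1)\|u\|^{p-2}$. By Taylor's formula, there is $c=c(p)>1$ such that
\[\|a+b\|^p\leq\|a\|^p+p\|a\|^{p-2}\langle a,b\rangle+c\big(\|a\|^{p-2}\|b\|^2+\|b\|^p\big)\]
for all $a,b\in H$. Let $\rho_0=c^{-1/2}$. If $a\in H$ and $b$ is a random vector in $H$ with mean zero, then
\begin{equation}\label{EqOneStep}
\begin{split}
\E\|a+\rho_0b\|^p&\leq\|a\|^{p-2}\big(\|a\|^2+\E\|b\|^2\big)+\E\|b\|^p\\
&\leq\big(\E\|a+b\|^2\big)^{p/2}+\E\|b\|^p.
\end{split}
\end{equation}

For $0\leq j\leq N$, let
\[g_j=\prod_{i>j}\big(P_i+\rho_0(\mathrm{Id}-P_i)\big)g\ \text{ and }\ \theta_j=\E\big(P_1\cdots P_j(g_j^2)\big)^{p/2}.\]
So, $\theta_0=\|T_{\rho_0}g\|_p^p$ and $\theta_N=\|g\|_2^p$. Given $j\geq1$, freeze the variables with index greater than $j$, and apply \eqref{EqOneStep} in the $j$-th variable with $H=L_2(Z_1\times\ldots\times Z_{j-1})$, $a=P_jg_j$ and $b=g_j-P_jg_j$. Here $a+\rho_0b=g_{j-1}$, and the norm of $H$ is at most the $L_p$-norm. Integrating over the frozen variables, we get
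\[\theta_{j-1}\leq\theta_j+\|g_j-P_jg_j\|_p^p\leq\theta_j+\|g-P_jg\|_p^p.\]
Summing over $j$ finishes the proof.
\end{proof}

We must work with $\rho$ close to $1$, and with vector valued functions. For $G\colon Z\to L_p$, write $\tn{G}=(\E\|G\|_p^p)^{1/p}$. Notice that $\E(G^2)$ is an element of $L_r$.

\begin{proposition}\label{PropNoise}
For all $\rho\in(0,1)$ and $\eps>0$, there is $C=C(p,\rho,\eps)$ such that, for every $Z$ as above and every $G\colon Z\to L_p$,
\[\tn{T_\rho G}\leq\eps\tn{G}+C\|\E(G^2)\|_r^{1/2}+C\Big(\sum_{j=1}^N\tn{G-P_jG}^p\Big)^{1/p}.\]
\end{proposition}

\begin{proof}
Consider first the same resampling operators on the infinite product $[0,1]^\N$. Then $(T_{e^{-t}})_{t\geq0}$ is a strongly continuous semigroup of self-adjoint operators on $L_2$ which are contractions on $L_1$ and on $L_\infty$. By a theorem of E. Stein, for such a semigroup, $t\mapsto T_{e^{-t}}$ is real analytic on $(0,\infty)$ with respect to the operator norm of $L_p$ (\cite[Chapter III, Theorem 1]{Stein}). Hence, a continuous linear functional on the space of operators which vanishes on $\{T_s\mid 0<s\leq\rho_0\}$ also vanishes on $T_\rho$. By the Hahn--Banach theorem, there are finitely many $c_i\in\R$ and $s_i\in(0,\rho_0]$ with $\|T_\rho-\sum_ic_iT_{s_i}\|\leq\eps$. Let $C=\sum_i|c_i|$. Since $T_{s_i}=T_{s_i/\rho_0}T_{\rho_0}$,
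\[\|T_\rho g\|_p\leq\eps\|g\|_p+C\|T_{\rho_0}g\|_p\]
for all $g\in L_p([0,1]^\N)$.

Each $Z_j$ is the image of $[0,1]$ under a measure preserving map, so this inequality holds for all $g\colon Z\to\R$ with the same $C$. Apply it, together with Lemma \ref{LemmaHyper}, to $g=G(\cdot)(\omega)$ for each $\omega\in\Delta$, and take $L_p$-norms in $\omega$.
\end{proof}

\section{Coarse rigidity of $L_p$}\label{SectionMain}

\begin{proof}[Proof of Theorem \ref{ThmFactor}]
Suppose that $L_p$ does not isomorphically embed into $X$. Let $L$ be given by Remark \ref{RemarkRescale} for $Y=L_p$, and let $K=\kappa L+1$. We fix all the constants before choosing the maps. Pick $\rho\in(0,1)$ with $4\kappa L^2(1-\rho)^{1/p}\leq1/8$, and let
\[\eps=\frac1{16LK}\ \text{ and }\ M=K^2\max_{k\in\N}k\rho^{2k}.\]
Let $C=C(p,\rho,\eps)$ be given by Proposition \ref{PropNoise}. As $p>2$, we can pick first $m\in\N$ and then $N\in\N$ such that
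\begin{equation}\label{EqConstants}
LC(3M)^{1/2}m^{1/p-1/2}\leq\frac1{16}\ \text{ and }\ 3L^2Cm^{1/p}N^{1/p-1/2}\leq\frac1{16}.
\end{equation}
Finally, let $\delta=\min\{N^{-1/2},(32Lm^{1/p})^{-1}\}$, and take $\psi\colon N^{1/2}\cdot B_{L_p}\to X$ and $\phi\colon X\to L_p$ satisfying \eqref{EqMaps} and $\psi(0)=0$.

For $n\in\N$, let $\Sigma_n\subset L_p$ be the set of $\{-1,1\}$-valued functions which are constant on each member of $\cD_n$. For $\bar n=(n_1<\ldots<n_N)$, the product $\Sigma_{\bar n}=\Sigma_{n_1}\times\ldots\times\Sigma_{n_N}$ is a discrete cube whose signs are indexed by $\cD_{\bar n}=\bigcup_j\cD_{n_j}$. We give it the uniform probability. For $x=(x_j)_j\in\Sigma_{\bar n}$, let
\[f(x)=N^{-1/2}\sum_{j=1}^Nx_j\ \text{ and }\ F(x)=\psi(f(x)).\]
At each point of $\Delta$, $f$ is a normalized sum of $N$ independent signs. So, for every Borel set $A$,
\begin{equation}\label{Eqf}
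\E\int_Af^2=|A|,\quad\E\int_A|f|^q\leq|A|,\quad\text{and}\quad\tn{1_Af}\leq\kappa|A|^{1/p}.
\end{equation}
In particular, $\tn{F}\leq K$ on each cube.

Let $F=\sum_{W\subset\cD_{\bar n}}w_W\,y_{\bar n,W}$ be the Walsh expansion of $F$ on $\Sigma_{\bar n}$. Here $w_W$ is the product of the signs indexed by $W$, and $y_{\bar n,W}\in X$. Define a random measure by
\[\nu_{\bar n}(A)=\sum_{W\subset\cD_{\bar n}}\rho^{2\#W}\Big(\sum_{I\in W}\frac{|A\cap I|}{|I|}\Big)y_{\bar n,W}^2.\]
By Parseval's identity, $\nu_{\bar n}(\Delta)\leq MK^{-2}\,\E(F^2)$ pointwise, and $\|\E(F^2)\|_r\leq\tn{F}^2\leq K^2$. So, $\nu_{\bar n}\in\cQ(X,M)$. As this set is compact, it contains
\[\nu=\lim_{n_1\to\cU}\ldots\lim_{n_N\to\cU}\nu_{\bar n}.\]
Let $A_1,\ldots,A_m$ be given by Corollary \ref{CorSplit} for $\nu$, and pick $n_0$ such that each $A_l$ is a union of members of $\cD_{n_0}$.

\begin{claim}\label{ClaimMazur}
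There are finitely supported probabilities $\pi_1,\ldots,\pi_N$ on $\N$, with $n_0<\mathrm{supp}(\pi_1)<\ldots<\mathrm{supp}(\pi_N)$, whose product $\pi$ satisfies
\[\Big\|\int\nu_{\bar n}(A_l)\,d\pi(\bar n)\Big\|_r\leq\frac{3M}m\ \text{ for all }l\leq m.\]
\end{claim}

\begin{proof}
Let $\nu_{n_1,\ldots,n_j}$ be the iterated limit of $\nu_{\bar n}$ in the last $N-j$ indices; for $j=0$, this is $\nu$. Suppose $\pi_1,\ldots,\pi_{j-1}$ have been chosen and let $\pi'$ be their product. As $\pi'$ has finite support,
\[\Big(\int\nu_{n_1,\ldots,n_{j-1},n}(A_l)\,d\pi'\Big)_{l\leq m}\longrightarrow\Big(\int\nu_{n_1,\ldots,n_{j-1}}(A_l)\,d\pi'\Big)_{l\leq m}\]
weakly in $(L_r)^m$ as $n\to\cU$. By Mazur's theorem, a convex combination of terms with $n$ beyond $n_0$ and the previous supports is within $M/(mN)$ of the limit in each coordinate. Its coefficients define $\pi_j$. After $N$ steps, the total error is at most $M/m$.
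\end{proof}

Let $Z_j$ be the disjoint union of the sets $\Sigma_n$, for $n\in\mathrm{supp}(\pi_j)$, with the mass $\pi_j(n)$ spread uniformly on $\Sigma_n$. Then $Z=Z_1\times\ldots\times Z_N$ is the disjoint union of the cubes $\Sigma_{\bar n}$, with weights $\pi(\bar n)$. From now on, $f$ and $F$ are functions on $Z$. The estimates \eqref{Eqf} remain valid.

Besides $P_j$ and $T_\rho$, we use two more operators on functions on $Z$. The operator $S_\rho$ acts on each cube by $S_\rho w_W=\rho^{\#W}w_W$. Equivalently, it keeps $\bar n$ fixed and resamples each sign with probability $1-\rho$. For $l\leq m$, let $\tau_l$ be the measure preserving involution of $Z$ which multiplies every $x_j$ by $-1$ on $A_l$, and let
\[\nabla_lH=\tfrac12(H-H\circ\tau_l).\]
On each cube, $\nabla_l$ fixes $w_W$ if an odd number of members of $W$ are contained in $A_l$, and it annihilates $w_W$ otherwise. So, $\nabla_l$ commutes with $S_\rho$. Both $S_\rho$ and composition with $\tau_l$ are tensor products of operators on the factors $Z_j$ which preserve constants and expectations. Hence, they commute with each $P_j$, and so with $T_\rho$. The operators $T_\rho$, $S_\rho$ and $\nabla_l$ are contractions for $\tn{\cdot}$.

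Let $G=T_\rho S_\rho F$, which takes values in $X$, and let
\[\Lambda=\Big(\sum_{l=1}^m\tn{\nabla_lG}^p\Big)^{1/p}.\]

\begin{claim}\label{ClaimLower}
$L\Lambda>1/4$.
\end{claim}

\begin{proof}
Let $x$ be a random point of $Z$, and let $x'$ be obtained from $x$ by the resampling which defines either $T_\rho$ or $S_\rho$. In both cases, for fixed $s\in\Delta$, the variables $\xi_j=x_j(s)-x_j'(s)$ are independent, symmetric, bounded by $2$, and nonzero with probability at most $1-\rho$. By \eqref{EqKhintchine} and convexity,
\[\E\Big|N^{-1/2}\sum_j\xi_j\Big|^p\leq\frac{\kappa^p}N\sum_j\E|\xi_j|^p\leq(2\kappa)^p(1-\rho).\]
Integrating in $s$, and using \eqref{EqMaps} and Jensen's inequality, we see that both $\tn{F-T_\rho F}$ and $\tn{F-S_\rho F}$ are at most $2\kappa L(1-\rho)^{1/p}+\delta$. Therefore,
\[\tn{\phi\circ G-f}\leq L\tn{G-F}+2\delta\leq4\kappa L^2(1-\rho)^{1/p}+4L\delta\leq\frac14.\]
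Let $A=\bigcup_lA_l$. By \eqref{Eqf} and H\"older's inequality,
\[\E\int_A(\phi\circ G)f\geq|A|-\frac14\geq\frac12.\]

On the other hand, $\tau_l$ changes the sign of $1_{A_l}f$. So, by \eqref{EqMaps} and \eqref{Eqf},
\[\E\int_{A_l}(\phi\circ G)f=\E\int_{A_l}\big(\nabla_l(\phi\circ G)\big)f\leq\big(L\tn{\nabla_lG}+\delta\big)|A_l|^{1/q}.\]
Summing over $l$ and using H\"older's inequality again, we obtain that $1/2\leq L\Lambda+\delta m^{1/p}\leq L\Lambda+1/32$.
\end{proof}

\begin{claim}\label{ClaimUpper}
$L\Lambda\leq3/16$.
\end{claim}

\begin{proof}
Let $G_l=\nabla_lS_\rho F$, so $\nabla_lG=T_\rho G_l$. We estimate the three terms given by Proposition \ref{PropNoise} for $G_l$.

First, as $f-f\circ\tau_l=2\cdot1_{A_l}f$, we have $\tn{G_l}\leq\tn{\nabla_lF}\leq\kappa L|A_l|^{1/p}+\delta$. Hence,
\[\Big(\sum_{l=1}^m\tn{G_l}^p\Big)^{1/p}\leq\kappa L+\delta m^{1/p}\leq K.\]
Second, if $\nabla_lw_W\neq0$, then some member of $W$ is contained in $A_l$. Parseval's identity on each cube thus gives $\E(G_l^2)\leq\int\nu_{\bar n}(A_l)\,d\pi$ pointwise. By Claim \ref{ClaimMazur},
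\[\|\E(G_l^2)\|_r\leq3M/m.\]
Third, changing the $j$-th coordinate of $x\in Z$ moves $f(x)$ by at most $2N^{-1/2}$. So,
\[\tn{G_l-P_jG_l}\leq\tn{F-P_jF}\leq2LN^{-1/2}+\delta\leq3LN^{-1/2}.\]
By Proposition \ref{PropNoise} and the triangle inequality in $\ell_p^m$,
\[\Lambda\leq\eps K+Cm^{1/p}(3M/m)^{1/2}+3LC(mN)^{1/p}N^{-1/2}.\]
By the choice of $\eps$ and \eqref{EqConstants}, each summand is at most $1/(16L)$.
\end{proof}

Claims \ref{ClaimLower} and \ref{ClaimUpper} are incompatible, so $L_p$ isomorphically embeds into $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorDecomp}]
By Proposition \ref{PropComplemented}, we can assume that $X$ is a complemented subspace of $L_p$. By Theorem \ref{ThmFactor}, $X$ contains an isomorphic copy of $L_p$. By \cite[Theorem 9.1]{JMST}, every subspace of $L_p$ isomorphic to $L_p$ has a further subspace which is isomorphic to $L_p$ and complemented in $L_p$. So, each of $X$ and $L_p$ is isomorphic to a complemented subspace of the other. Since $L_p$ is isomorphic to $\ell_p(L_p)$, Pe\l czy\'nski's decomposition method (\cite[Theorem 2.2.3]{AK}) shows that $X$ is isomorphic to $L_p$.
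\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Restricting the two maps of a coarse equivalence to balls gives both factorizations required in Corollary \ref{CorDecomp}.
\end{proof}

\begin{remark}\label{RemarkSmallp}
The hypothesis $p>2$ is essential for our argument. It gives the reflexivity of $L_{p/2}$, it is used in Lemmas \ref{LemmaCone} and \ref{LemmaHyper}, and it makes the exponent $1/p-1/2$ in \eqref{EqConstants} negative. As a coarse equivalence has no adjoint, the case $1<p<2$ does not follow by duality, and we do not know whether Theorem \ref{ThmMain} holds in that range.
\end{remark}

\end{document}
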